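# Free double arrangements and Hirzebruch's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible complex hyperplane arrangement of rank at least three is free with constant multiplicity two if and only if it is the reflection arrangement of a finite complex reflection group. The proof also answers Hirzebruch's 1985 question: every arrangement of $3m$ lines in $\mathbb{CP}^2$ with $m+1$ intersection points on each line is a reflection arrangement. The higher-dimensional version of this question, posed by de Borbon and Panov, is settled as well.

## 1. Introduction

Let $\mathcal A$ be an essential irreducible arrangement of $N$ hyperplanes $H=\ker\alpha_H$ in $V=\mathbb C^\ell$. The letter $X$ always denotes a flat of codimension two, and $n_X$ is the number of hyperplanes containing it. For $c\ge1$, the multiarrangement $(\mathcal A,c)$ is *free* if
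$$D(\mathcal A,c)=\{\theta\in\operatorname{Der}\mathbb C[V] : \alpha_H^{c}\mid\theta(\alpha_H)\text{ for all }H\}$$
is a free $\mathbb C[V]$-module.

**Constant multiplicities.** For Coxeter arrangements, Solomon and Terao [ST] proved that $(\mathcal A,2)$ is free, and Terao [T] proved this for every $c$. Hoge, Mano, Röhrle and Stump [HMRS] extended this to well-generated complex reflection groups. Their multiplicities depend on the orders of the reflections.

Converses were known within special families. DiPasquale [D] treated graphic arrangements, and Mücksch, Röhrle and Wiesner [MRW] treated connected subgraph arrangements. In the latter family, a constant multiplicity $c>1$ is free only on the Coxeter arrangements of type $A$, and on one arrangement of seven planes with $c=3$.

**Hirzebruch's problem.** Hirzebruch [H] asked whether every arrangement of $3m$ complex lines with $m+1$ intersection points on each line is a reflection arrangement. Panov [P] proved this for real lines and conjectured it in general; see also [dB].

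De Borbon and Panov [BP1] call $\mathcal A$ a *Hirzebruch arrangement* if

- each hyperplane contains exactly $(1-2/\ell)N+1$ flats $X$, and
- each flat of codimension $r$ lies in at most $rN/\ell$ hyperplanes.

They showed that reflection arrangements are Hirzebruch and left the converse open. In [BP2] they related this condition to Dunkl connections.

Given a Hermitian inner product on $V$, let $P_Y$ denote the orthogonal projection onto $Y^\perp$. We call the inner product a *Dunkl metric* if
$$\sum_{H\supset X}P_H=\frac{n_X}{2}P_X\qquad\text{for every }X.$$

**Theorem A.** *Let $\ell\ge3$. The following are equivalent.*

*(a) $\mathcal A$ is the reflection arrangement of a finite complex reflection group.*

*(b) $(\mathcal A,2)$ is free.*

*(c) $\mathcal A$ is a Hirzebruch arrangement.*

*(d) $\mathcal A$ has a Dunkl metric.*

*When these hold, all exponents of $(\mathcal A,2)$ equal $2N/\ell$.*

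**Corollary B.** *An arrangement of $3m$ lines in $\mathbb{CP}^2$ with $m+1$ intersection points on each line is a triangle, or the reflection arrangement of $G(r,r,3)$ or $G(r,1,3)$ with $r\geq 2$, or of one of $G_{23},\dots,G_{27}$.*

**Corollary C.** *Let $\ell\ge3$. If $(\mathcal A,c)$ is free for infinitely many $c$, then $\mathcal A$ is a reflection arrangement. For real $\mathcal A$, the following are equivalent: $\mathcal A$ is a Coxeter arrangement; $(\mathcal A,2)$ is free; $(\mathcal A,c)$ is free for infinitely many $c$; $(\mathcal A,c)$ is free for all $c$.*

The hypothesis $\ell\geq3$ is necessary, since every rank two multiarrangement is free. The seven planes of [MRW] show that $2$ cannot be replaced by $3$.

The equivalence of (c) and (d) is essentially due to [BP2]. The new implications are (b)⇒(d), (a)⇒(b) for all groups, and above all (d)⇒(a).

The main case is rank three. We first show that the lines through each intersection point are in electrostatic equilibrium (§3). If a line were not a mirror, it would then carry two or three rational vector fields with too many zeros (§§4–6).

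One cited result is computer-assisted: the classification of equilibria of six points on the sphere [ABC+]. It enters only through Lemma 5.1(ii).

## 2. Dunkl metrics

We use a standard case of the Kempf–Ness theorem [KN]. Suppose $n$ nonzero vectors in $\mathbb C^r$ are such that every nonzero proper subspace $U$ contains fewer than $n\dim U/r$ of them. Then there is a Hermitian inner product, unique up to scale, for which the orthogonal projections onto these vectors sum to $(n/r)I$.

Choose a nonzero subspace $U_1\subset V^*$ maximizing $\#\{H:\alpha_H\in U_1\}/\dim U_1$, and of least dimension among such subspaces. Repeat in $V^*/U_1$ with the remaining forms. This gives
$$0=U_0\subset U_1\subset\dots\subset U_p=V^*.$$
Put $r_i=\dim U_i/U_{i-1}$, and let $r_i\mu_i$ be the number of forms in $U_i\setminus U_{i-1}$. We call these forms the $i$th *layer*. Then $\mu_1\ge\dots\ge\mu_p$. Since $\sum_X n_X(n_X-1)=N(N-1)$, we may define
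$$\Lambda=N+\sum_X\Big(\frac{n_X^2}{2}-n_X\Big)=N^2-\frac12\sum_Xn_X^2 .$$

The next lemma extends the trace argument of [BP2] to unstable arrangements.

**Lemma 2.1.** *We have $\sum r_i\mu_i^2\ge\Lambda$. If equality holds, then $p=1$ and $\mathcal A$ has a Dunkl metric.*

*Proof.* For $\alpha_H$ in the $i$th layer, let $\hat\alpha_H$ be its image in $U_i/U_{i-1}$. Give each quotient its Kempf–Ness metric, take their orthogonal sum, and scale so that $|\hat\alpha_H|=1$. Let $S$ be the sum of the projections onto all $\hat\alpha_H$, and $S_X$ the sum over $H\supset X$. Then
$$\sum r_i\mu_i^2=\operatorname{tr}S^2=N+\sum_X(\operatorname{tr}S_X^2-n_X).$$
Each $S_X$ has trace $n_X$ and rank at most two. This proves the inequality. Equality means that every $S_X$ is $n_X/2$ times a projection of rank two.

Assume equality, and let $X=H\cap K$ with $\alpha_H,\alpha_K$ in the $i$th layer. Their span injects into $U_i/U_{i-1}$. Otherwise $S_X$ would have rank one, or eigenvalues $n_X-1\ge2$ and $1$. Hence
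$$\sum_{K'\supset X}\langle\hat\alpha_H,\hat\alpha_{K'}\rangle\alpha_{K'}=\frac{n_X}2\alpha_H .$$
Sum these relations over all such $X\subset H$. This shows that $\sum_K\langle\hat\alpha_H,\hat\alpha_K\rangle\alpha_K$, taken over the layer, is a multiple of $\alpha_H$. Projecting to $U_i/U_{i-1}$ shows that the multiple is $\mu_i$.

Thus $\alpha_H$ is a linear function of $\hat\alpha_H$, so the layer spans a space of dimension $r_i$. Therefore $\mathcal A$ is the product of its layers, and $p=1$. ∎

**Proof that (c)⇔(d).** Under (c), all $\mu_i$ equal $N/\ell$. Also $\sum_Xn_X=N(N+1-2N/\ell)$, which gives $\Lambda=N^2/\ell$. Lemma 2.1 applies.

Under (d), $\sum_HP_H$ commutes with every $P_H$. By irreducibility it equals $(N/\ell)I$. Applying it to a normal vector of $H$ gives
$$N/\ell=1+\sum_{X\subset H}(n_X/2-1).$$
Together with $\sum_{X\subset H}(n_X-1)=N-1$, this gives the required number of flats. For the inequality, take the trace on $Y^\perp$ in $\sum_{H\supset Y}P_H\le (N/\ell)I$. ∎

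**Proof that (b)⇒(d).** Suppose more generally that $(\mathcal A,c)$ is free, with homogeneous basis $\theta_i$ of degrees $\delta_1\ge\dots\ge\delta_\ell$.

Let $x_1,\dots,x_r$ be a basis of $U_j$. Some $r\times r$ minor of $(\theta_i(x_l))$ is nonzero, and it is divisible by $\prod_{\alpha_H\in U_j}\alpha_H^c$. So
$$\delta_1+\dots+\delta_r\ge c\sum_{i\le j}r_i\mu_i .$$
Abel summation and the Cauchy–Schwarz inequality now give $\sum\delta_i^2\ge c^2\sum r_i\mu_i^2$.

Let $\delta_X,\delta_X'$ be the exponents of the rank two localization at $X$, and put $\Delta_X=|\delta_X-\delta'_X|$. By [ATW, Cor. 4.6], $\sum_{i<j}\delta_i\delta_j=\sum_X\delta_X\delta'_X$. Therefore
$$c^2\sum r_i\mu_i^2\ \le\ \sum\delta_i^2\ =\ c^2\Lambda+\frac12\sum_X\Delta_X^2. \tag{2.1}$$

For $c=2$, the local exponents are $(n_X,n_X)$ [WY]. Lemma 2.1 then gives (d). Moreover $\sum\delta_i=2N$ and $\sum\delta_i^2=4N^2/\ell$, so all $\delta_i$ equal $2N/\ell$. ∎

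## 3. Rigidity and equilibrium

From here until the end of §6.1, $\ell=3$ and a Dunkl metric is fixed. We call the flats $X$ *points* and put $a_X=n_X/2-1$. Each $H$ contains $N/3+1\ge3$ points, and
$$\sum_{X\subset H}(a_X-1)=-2. \tag{3.1}$$
In particular, each $H$ contains at least two points with $n_X\le3$, and at least one with $n_X\ge3$.

A system $dY=\big(\sum A_H\,d\log\alpha_H\big)Y$ is flat exactly when
$$\Big[A_H,\sum_{K\supset X}A_K\Big]=0\qquad(H\supset X). \tag{3.2}$$
The Chen–Kohno theorem [C, K] identifies two completed algebras by means of the iterated integral expansion of monodromy. One is the group algebra of the fundamental group of the complement. The other is the algebra generated by symbols $A_H$ subject to (3.2).

Let $\rho_\kappa$ be the monodromy representation for $A_H=\kappa P_H$.

**Lemma 3.1.** *For small real $\kappa$ and every loop $\gamma$, we have $\operatorname{tr}\rho_\kappa(\gamma^{-1})=\overline{\operatorname{tr}\rho_\kappa(\gamma)}$.*

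*Proof.* The representation $\rho^\dagger_\kappa(\gamma)=\rho_{\bar\kappa}(\gamma^{-1})^*$ is holomorphic in $\kappa$ and trivial at $\kappa=0$. By Chen–Kohno, it is the monodromy of formal series $A_H(\kappa)$ that satisfy (3.2) and vanish at $0$.

Along a fixed meridian of $H$, the monodromy is $I+2\pi iA_H$ plus terms of higher order in the $A_K$. The inverse function theorem therefore shows that the series converge and that $A_H=\kappa P_H+O(\kappa^2)$.

For small $\kappa$, this meridian's monodromy is conjugate both to $e^{2\pi iA_H}$ and to $e^{2\pi i\kappa P_H}$. Thus $R_H(\kappa)=A_H(\kappa)/\kappa$ is a holomorphic family of rank one idempotents with $R_H(0)=P_H$.

The operator $R_X=\sum_{H\supset X}R_H$ has a simple eigenvalue near $0$, with eigenline $X(\kappa)$. Each $R_H$ with $H\supset X$ preserves this line, and kills it by continuity. So the planes $H(\kappa)=\ker R_H(\kappa)$ have the same incidences as $\mathcal A$.

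On $V/X(\kappa)$, the operator $R_X$ is the scalar $n_X/2$. Indeed, if $n_X\ge3$ it preserves three distinct lines. If $n_X=2$, it is the sum of two commuting rank one idempotents with distinct kernels.

By (c)⇒(d), the deformed arrangement has a Dunkl metric, with projections $P_H(\kappa)$. Write
$$R_H-P_H(\kappa)=b_H\otimes\alpha_{H(\kappa)},\qquad b_H\in H(\kappa).$$
On $V/X(\kappa)$, these differences are nilpotent and sum to zero over $H\supset X$. Up to three nonzero nilpotent $2\times2$ matrices with distinct kernels are linearly independent. Hence $b_H\in X(\kappa)$ whenever $n_X\le3$. Each plane contains two such points, so $b_H=0$.

Thus for each small complex $\kappa$, all $R_H(\kappa)$ are self-adjoint for some Hermitian metric. Consequently
$$\operatorname{tr}(R_{H_1}\cdots R_{H_r})=\overline{\operatorname{tr}(R_{H_r}\cdots R_{H_1})}.$$
Both traces are holomorphic in $\kappa$, so they are constant. The iterated integral expansion now gives $\operatorname{tr}\rho_\kappa^\dagger=\operatorname{tr}\rho_\kappa$. ∎

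The planes through $X$ define $n=n_X$ points of the round sphere $\mathbb P(X^\perp)$. Let $z$ be a ratio of orthonormal coordinates on $X^\perp$, and let $z_1,\dots,z_n$ be these points. They are *in equilibrium* if they form a critical point of the product of their mutual chordal distances. At a finite point $z_i$, the critical point equation is
$$\sum_{l\ne i}\frac1{z_i-z_l}=\frac{(n-1)\bar z_i}{1+|z_i|^2}, \tag{3.3}$$
where a term with $z_l=\infty$ is omitted.

**Proposition 3.2.** *At every $X$, the points $z_i$ are in equilibrium.*

*Proof.* If $n=2$, they are antipodal. So let $n\ge3$, and choose $z$ so that all $z_i$ are finite.

*Step 1: a scalar equation.* Fix $0\ne v_0\in X$. Apply Lemma 3.1 to loops $v_0+\varepsilon\gamma$ with $\gamma\subset X^\perp$, and let $\varepsilon\to0$. The same trace identity follows for the rank two system on $X^\perp$. Restrict it to the line $(z,1)$ and twist by a unitary character. We find that
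$$Y'=\kappa\sum_i\frac{P_i-\frac12}{z-z_i}\,Y$$
has monodromy in $SL_2(\mathbb C)$ with real traces, for small real $\kappa$.

Here $P_iY=w_i(Y_1-z_iY_2)(1,-\bar z_i)$, with $w_i=(1+|z_i|^2)^{-1}$. Put
$$L=\sum\frac1{z-z_i},\qquad M=\sum\frac{w_i\bar z_i}{z-z_i},\qquad \psi=Y_1-zY_2 .$$
Using $\sum P_i=\frac n2 I$, we obtain
$$\psi'=\tfrac\kappa2L\psi+(\tfrac{\kappa n}2-1)Y_2,\qquad Y_2'=-\kappa M\psi-\tfrac\kappa2LY_2.$$
Hence
$$\psi''=T_\kappa\psi,\qquad T_\kappa=\kappa\big(\tfrac12L'+M\big)+\kappa^2\big(\tfrac14L^2-\tfrac n2M\big).$$
Every $\psi/z$ is holomorphic at $\infty$. With $s=1-\kappa$, the local exponents at $z_i$ are $(1\pm s)/2$. Let $\psi_\pm$ be the corresponding local solutions with leading coefficient $1$.

It suffices to prove that $T_{1-s}=T_{1+s}$. This identity says $2(n-1)M=L'+L^2$, and taking residues gives (3.3).

*Step 2: an invariant form.* Choose solutions $\psi_1,\psi_2$ with fixed initial conditions and Wronskian $1$. In a suitable basis, the monodromy around $z_i$ is $I+2\pi i\kappa(P_i-\frac12)+O(\kappa^2)$. The $P_i$ have no common eigenvector, so the monodromy is irreducible for small $\kappa\ne0$.

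Since the traces are real, for small real $\kappa\neq0$ there is a nonzero Hermitian matrix $b$, unique up to scale, such that
$$h_\kappa=\sum b_{\mu\nu}\psi_\mu\bar\psi_\nu$$
is single-valued. The conditions on $b$ are linear and real-analytic in $\kappa$. We may therefore choose a nowhere zero real-analytic solution $b(\kappa)$ on all of $\mathbb R$.

Differentiating at $\kappa=0$ shows that the limiting form makes all $P_i$ self-adjoint. It is therefore definite, and we take it positive.

*Step 3: $h_\kappa\ge0$ for $0<\kappa\le1$.* The set of $\kappa\in(0,1)$ with $h_\kappa\ge0$ is nonempty and closed. We show that it is open.

Near $z_i$ we have $h_\kappa=A_i|\psi_-|^2+B_i|\psi_+|^2$. It is enough to show that $h_\kappa\geq0$ forces all $A_i>0$ and $h_\kappa>0$ away from the $z_i$. At $\infty$ we use $h_\kappa/|z|^2$.

This is clear if $b$ is definite. If $b$ is indefinite, then $A_i\neq0$. Also $h_\kappa$ would change sign at any zero, because a ratio of independent solutions is an open map.

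If $b$ has rank one, then $h_\kappa=|\psi|^2$ and $\psi'/\psi$ is rational. By the residue theorem, the exponents of $\psi$ at the $z_i$ and the number of its other zeros on $\mathbb P^1$ add up to $1$. Each exponent is $\kappa/2$ or $1-\kappa/2$. As $n\geq 3$, all exponents are $\kappa/2$ and there are no other zeros. This proves openness.

By continuity, $h_1\ge0$. The matrix $b(1)$ does not have rank one, since $n/2>1$. It is not definite, since the local monodromies have nontrivial Jordan blocks. So it is indefinite, and $h_1>0$ away from the $z_i$.

*Step 4: uniqueness.* Normalize $\det b=-1$ near $\kappa=1$, and put $\zeta=z-z_i$. For small real $s\ne0$ there is a real number $C=C(s)$ with
$$h_{1-s}=\frac{C|\psi_-|^2-C^{-1}|\psi_+|^2}{s}.$$
Boundedness at one fixed $\zeta$ gives $\log|C|=O(s)$. Hence, uniformly for small $s$ and $\zeta$,
$$h_{1-s}=\pm\frac{2|\psi_+\psi_-|}{s}\sinh\big(s(-\log|\zeta|+O(1))\big).$$
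The sign is $+$ because $h_1>0$. So for small $s$ of either sign, $h_{1-s}$ is positive away from the $z_i$, and is comparable to $|\zeta|^{1-|s|}$ near them.

We finish with the classical uniqueness argument for hyperbolic cone metrics. The normalization gives $(\log h)_{z\bar z}=-h^{-2}$. Thus $U=\log(h_{1-s}/h_{1+s})$ is bounded, and is strictly subharmonic where it is positive. Then $\max(U,0)$ is a bounded subharmonic function on a punctured sphere. It is therefore constant, and so is zero.

By symmetry $U=0$. Since $T=h_{zz}/h$, we get $T_{1-s}=T_{1+s}$. ∎

## 4. Expansion along a plane

### 4.1. Moments

Fix $H=\{x=0\}\in\mathcal A$, with $x$ a unit linear form. For each $X\subset H$, choose orthonormal coordinates $(x,y,u)=(x,y_X,u_X)$ with $X=\{x=y=0\}$. We often omit the subscript $X$.

The other planes through $X$ are $y=t_ix$, for $1\le i\le n-1$. Put
$$w_i=\frac1{1+|t_i|^2},\qquad p_m=\sum t_i^m,\qquad d_m=\sum w_it_i^m,\qquad c_m=p_m-d_m .$$
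The Dunkl condition says that $d_0=a+1$, $c_0=a$ and $d_1=0$. Multiply the equation (3.3) at $t_i$ by $t_i^{m+1}$ and sum over $i$. This gives
$$2(n-1)d_m=(m+1)p_m-\sum_{0<i<m}p_ip_{m-i}\qquad(m\ge1). \tag{4.1}$$
In particular $p_1=c_1=0$.

Let $e$ be the least positive integer such that $p_e(X)\ne0$ for some $X\subset H$. Then $e\ge2$.

**Theorem 4.1.** *If $e\nmid m$, then $p_m(X)=0$ for all $X\subset H$. Consequently the unitary reflection of order $e$ in $H$ preserves $\mathcal A$.*

The second statement follows from the first, because power sums determine the set $\{t_i\}$.

We prove the theorem by contradiction. **Until the end of §6.1, let $j$ be the least positive integer not divisible by $e$ such that some $p_j(X)\neq0$.** By Newton's identities,
$$p_e(X)\ne0\ \Rightarrow\ n_X\ge e+1,\qquad p_j(X)\ne0\ \Rightarrow\ n_X\ge j+1. \tag{4.2}$$

### 4.2. The product

Take the $\alpha_K$ of unit length, with dual unit normals $\alpha_K^*$. At a point $v$ of the complement, define
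$$\xi\circ\eta=\sum_K\frac{\alpha_K(\xi)\alpha_K(\eta)}{\alpha_K(v)}\,\alpha_K^*=\partial_\xi\partial_\eta\Phi,\qquad\Phi=\sum_K\alpha_K^*\,\alpha_K\log\alpha_K .$$
This product, familiar from Veselov's $\vee$-systems, is commutative. By (3.2) it is associative.

On $H$, define
$$W_m=\sum_Xd_m\,y_X^{1-m}\partial_{y_X},\qquad F_m=\sum_Xc_m\,y_X^{-m},\qquad \Gamma=\sum_Xa_X\,d\log y_X .$$
Expanding geometric series gives, for $\xi\in H$,
$$\begin{aligned}
\partial_x\circ\partial_x&=\Big(\frac1x-\sum_{l\ge2}x^{l-1}F_l\Big)\partial_x+\sum_{l\ge2}x^{l-2}W_l,\\
\partial_x\circ\xi&=\Big(\Gamma(\xi)-\sum_{l\ge2}\frac{x^l}{l}\partial_\xi F_l\Big)\partial_x+\sum_{l\ge2}\frac{x^{l-1}}{l-1}\partial_\xi W_l .
\end{aligned}\tag{4.3}$$
For $\xi,\eta\in H$, the value of $\xi\circ\eta$ at $x=0$ is
$$\xi*\eta=\sum_X(a_X+1)\frac{y_X(\xi)y_X(\eta)}{y_X}\,\partial_{y_X}.$$
The operations $*$ and $\Gamma$ are the tangential and normal parts of the restricted connection of [CHL].

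We need one more invariant of $X$. For $K\not\supset X$, write $\alpha_K=b_K(u-\lambda_K(x,y))$. Up to linear terms, the $u$-component of $\Phi$ is
$$\sum|b_K|^2(u-\lambda_K)\log(u-\lambda_K).$$
Put $\sigma_r=\sum|b_K|^2\lambda_K^r$. Then $\sigma_1=0$, because $\sum P_K$ is scalar. By irreducibility, some $\lambda_K$ is nonzero.

Let $k=k_X\ge2$ be the least positive integer with $\sigma:=\sigma_k\neq0$. Up to linear terms, near $(0,0,1)$ we have
$$\Phi^u=\frac N3\,u\log u+\frac{\sigma(x,y)}{k(k-1)}u^{1-k}+O(|(x,y)|^{k+1}). \tag{4.4}$$
It follows that $W_l^u=O(y^{k-l})$ near $X$. It also follows that the coefficient of $x^ly^{k-l}$ in $\sigma$ vanishes whenever $l\ge1$ and $W_l=0$.

### 4.3. Obstruction fields

Fix $m\ge2$ and consider the flat system
$$\partial_\xi Z+(m-1)\,\xi\circ Z=0\qquad(\xi\in V). \tag{4.5}$$
In the $x$-direction its exponents are $1-m,0,0$. We seek a solution of the $x$-equation in the form
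$$Z=\sum_{i\ge0}f_ix^{i+1-m}\partial_x+\sum_{i\ge2}x^{i-m}\eta_i,\qquad f_0=1,\quad\eta_i\in H.$$
By (4.3), $f_1=0$, and for $i\ge2$,
$$\begin{aligned}
(m-i)\eta_i&=(m-1)G_i,\qquad G_i:=\sum_{l=2}^{i}\Big(f_{i-l}W_l+\frac{\partial_{\eta_{i-l}}W_l}{l-1}\Big),\\
i f_i&=(m-1)\Big(\sum_{l=2}^{i}\Big(f_{i-l}F_l+\frac{\partial_{\eta_{i-l}}F_l}{l}\Big)-\Gamma(\eta_i)\Big).
\end{aligned}\tag{4.6}$$
Here $\eta_0=\eta_1=0$. The recursion can be solved for $i<m$. Define $\Omega_m=G_m$, the obstruction at $i=m$.

The field $\Omega_m$ is a rational vector field on $H$. Its coefficients are homogeneous of degree $1-m$ and regular away from the $X$. Induction in (4.6) gives, near $X$,
$$f_i=O(y^{-i}),\qquad\eta_i=O(y^{1-i}),\qquad\eta_i^u=O(y^{k-i}).$$
Hence
$$\Omega_m=O(y^{1-m}),\qquad\Omega_m^u=O(y^{k-m}). \tag{4.7}$$

**Lemma 4.2.** *For $\xi\in H$,*
$$\partial_\xi\Omega_m+(m-1)\big(\xi*\Omega_m-\Gamma(\xi)\Omega_m\big)=0. \tag{4.8}$$

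*Proof.* Work near a general point of $H$. By the Frobenius method, the $x$-equation has a solution with leading term $x^{1-m}\partial_x$ and logarithmic part $Z_1\log x$. Here $Z_1$ is holomorphic and $Z_1|_{x=0}=-(m-1)\Omega_m$.

Take a solution $Z$ of the full system (4.5) with leading term $g\,x^{1-m}\partial_x$, where $g\neq0$. The leading term of the tangential equation gives $\partial_\xi g=-(m-1)\Gamma(\xi)g$.

Continuing $Z$ around $H$ changes it by $2\pi i\,gZ_1$. So $gZ_1$ also solves (4.5). Setting $x=0$ in its tangential equation gives (4.8). ∎

The residue of (4.8) at $X$ shows that a nonzero $\Omega_m$ has leading term a multiple of either
$$y^{1-m}\partial_y\qquad\text{or}\qquad y^{(m-1)a}\partial_u .$$
In the first case we call $X$ a *pole* of $\Omega_m$.

By (4.1), $W_l$ and $F_l$ vanish when $l<j$ and $e\nmid l$. So (4.6) gives $\Omega_e=W_e$ and $\Omega_j=W_j$. By (4.1) again, the poles of these two fields are the points with $p_e\ne0$ and $p_j\ne0$, respectively. In particular both fields are nonzero.

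### 4.4. Counting zeros

For nonzero fields $\Omega_m$ and $\Omega_{m'}$ with $m\neq m'$, define
$$\omega_m(X)=\begin{cases}a-m&\text{if $X$ is a pole of }\Omega_m,\\ ma&\text{otherwise,}\end{cases}$$
$$\omega_{m,m'}(X)=\begin{cases}k+a-m-m'&\text{if $X$ is a pole of both,}\\ m'a-m&\text{if $X$ is a pole of $\Omega_m$ only,}\\ ma-m'&\text{if $X$ is a pole of $\Omega_{m'}$ only,}\\ (m+m'-1)a&\text{if $X$ is a pole of neither.}\end{cases}$$

**Lemma 4.3.** *We have $\sum_{X\subset H}\omega_m(X)\le-m$ and $\sum_{X\subset H}\omega_{m,m'}(X)\le-m-m'$.*

*Proof.* Let $E$ be the Euler field on $H$. Regard $\Omega_m\wedge E$ and $\Omega_m\wedge\Omega_{m'}$ as rational functions on $H$.

The first is nonzero. Indeed $\xi*E=\frac N3\xi$, so no nonzero field parallel to $E$ satisfies (4.8).

Suppose the second vanished. Wedging the two equations (4.8) with the corresponding fields would give
$$\Omega_m\wedge\partial_\xi\Omega_m=\Omega_m\wedge(\xi*\Omega_m)=0.$$
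Then $\Omega_m$ would have a constant direction, equal or orthogonal to every $X\subset H$. This is impossible, since $H$ contains at least three points.

By the leading terms above and (4.7), the order of $\Omega_m\wedge E$ at $X$ is at least $1-m$ at a pole, and at least $(m-1)a+1$ otherwise. In the four cases defining $\omega_{m,m'}$, the order of $\Omega_m\wedge\Omega_{m'}$ is at least
$$k+1-m-m',\quad 1-m+(m'-1)a,\quad 1-m'+(m-1)a,\quad (m+m'-2)a+1 .$$
The two functions are regular away from the $X$. So their orders at the $X$ sum to at most their degrees, which are $2-m$ and $2-m-m'$. Adding (3.1) gives the result. ∎

## 5. Common poles

At a point $X$, write
$$Q(z)=z\prod_i(1-t_iz)=\sum_{i=0}^{n-1}q_iz^{i+1}.$$
Then $q_0=1$, $q_1=0$, and
$$p_2=-2q_2,\qquad p_3=-3q_3,\qquad p_5=5(q_2q_3-q_5).$$

**Lemma 5.1.** *Suppose $q_2q_3\neq0$.*

*(i) We have $n\ge5$.*

*(ii) If $n=6$, then $q_5/(q_2q_3)$ is not a negative rational number.*

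*Proof.* (i) Clearly $n\geq 4$. If $n=4$, the three $t_i$ satisfy $\sum t_i=\sum w_it_i=0$.

If they span $\mathbb C$ over $\mathbb R$, these two relations are proportional. Then the $t_i$ form an equilateral triangle centred at $0$, and $p_2=0$.

Otherwise we may assume they are real. The function $t/(1+t^2)$ is odd, and strictly subadditive on $(0,\infty)$. So some $t_i$ is zero, and $p_3=0$.

(ii) By [ABC+], the equilibria of six points on the unit sphere $S^2$ are exactly:

- the regular hexagon;
- the regular octahedron;
- a pentagonal pyramid;
- the right triangular prism with its triangles at heights $\pm\mu$, where $\mu^2=(2\sqrt6-3)/5$.

The first two have a half-turn symmetry about each vertex, so $q_3=0$. For the others, the ratio is invariant under scaling of $t$. We may therefore use any Möbius coordinate with its pole at the chosen vertex, translated so that $\sum t_i=0$.

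At the apex of the pyramid, $q_2=q_3=0$. For a base vertex, place the base at $z^5=1$ and the apex at $\infty$, and use $t=(z+1)/(z-1)$. The other five vertices are the roots of $(t-1)(t^4+2t^2+\frac15)$. After translation,
$$(q_2,q_3,q_5)=\Big(\frac85,-\frac{24}{25},-\frac{704}{3125}\Big).$$
The ratio is $11/75$.

Place the prism at $z^3=1$ and $z^3=\big(\frac{1+\mu}{1-\mu}\big)^3$, and use the same $t$. Since $5\mu^4+6\mu^2=3$, the other five vertices are the roots of
$$(t^2+\tfrac13)(t^3-5\mu t^2+3t-\tfrac53\mu).$$
Put $\varepsilon=\frac13-\mu^2$. After translation,
$$(q_2,q_3,q_5)=\big(10\varepsilon,\ 20\mu\varepsilon,\ 4\mu\varepsilon(\tfrac13+\mu^2)\big).$$
The ratio is $\dfrac{1+3\mu^2}{50(1-3\mu^2)}$, which is irrational. ∎

**Lemma 5.2.** *The polynomial $\sigma(z):=\sigma(z,1)$ satisfies*
$$n(n-1)Q\sigma''-2(n-1)(k-1)Q'\sigma'+k(k-1)Q''\sigma=0 .$$

*Proof.* For $\xi,\eta\in X^\perp$, let $\xi\bullet\eta\in X^\perp$ be the part of $\xi\circ\eta$ coming from the planes through $X$. It is homogeneous of degree $-1$ in $v=(x,y)$, and $v\bullet\eta=\frac n2\eta$. The remaining part is holomorphic at $v=0$, $u=1$.

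Take the terms of degree $k-3$ in the $u$-component of associativity. By (4.4), they give
$$\operatorname{Hess}\sigma(\xi\bullet\eta,\zeta)=\operatorname{Hess}\sigma(\xi,\eta\bullet\zeta).$$
Putting $\zeta=v$ and $\xi=\eta=\partial_x$, we obtain
$$(k-1)\,d\sigma(\partial_x\bullet\partial_x)=\tfrac n2\sigma_{xx}.$$
At $(x,y)=(z,1)$ we have $\sigma_y=k\sigma-z\sigma'$ and
$$\partial_x\bullet\partial_x=\Big(\frac1z-\sum_{l\ge2} c_lz^{l-1}\Big)\partial_x+\sum_{l\ge2} d_lz^{l-2}\,\partial_y .$$
Finally,
$$\frac{Q'}Q=\frac1z-\sum_{l\ge2} p_lz^{l-1},\qquad\frac{Q''}Q=-2(n-1)\sum_{l\ge2} d_lz^{l-2},$$
where the second identity follows from (4.1). Substitution gives the equation. ∎

**Proposition 5.3.** *If $X$ is a pole of both $\Omega_e$ and $\Omega_j$, then $k+a\ge e+j$. If moreover $(e,j)=(2,3)$, then $k+a\ge\frac{11}2$.*

*Proof.* By (4.2) and Lemma 5.1(i), $n\ge j+1$ and $n\ge5$. Write $\sigma=\sum_{l\le k}s_lz^l$. We have $q_eq_j\ne0$. Also $q_l=s_l=0$ when $l<j$ and $e\nmid l$.

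Lemma 5.2 says that, for every $m$,
$$\sum_{i+l=m}\beta(i,l)\,q_is_l=0, \tag{$E_m$}$$
where
$$\beta(i,l)=n(n-1)l(l-1)-2(n-1)(k-1)(i+1)l+k(k-1)i(i+1).$$
We use the special values
$$\begin{aligned}
\beta(0,l)&=(n-1)\,l\,\big(n(l-1)-2(k-1)\big),\\
\beta(n-1,l)&=n(n-1)(k-l)(k-l-1),\\
\beta(i,k)&=k(k-1)(n-1-i)(n-2-i).
\end{aligned}$$

*Case 1: $s_0=0$.* Let $r\ge e$ be the order of $\sigma$ at $0$. Then $\beta(0,r)=0$, which says that $k+a=rn/2$.

If $r\ge3$, then $k+a\ge r(j+1)/2\ge r+j\ge e+j$.

If $r=2$, then $e=2$ and $k+a=n$, so we need only exclude $n=j+1$. In that case $j\ge5$ and $4\le k=(j+3)/2<j$. Thus $\sigma$ is even, and $(E_{j+2})$ reads $\beta(n-1,2)q_js_2=0$. This is false.

*Case 2: $s_0\neq0$.* Scale so that $s_0=1$. By $(E_j)$, $s_j\ne0$, so $k\ge j$.

Suppose that $k+a<e+j$. Then $a<e$, so $j\le n-1\le2e$, and hence $j<2e$. Also $k<e+(j+1)/2\le2e$.

For $e\le m<2e$ we have $n(m-1)>4(e-1)\ge2(k-1)$. So $(E_m)$ gives
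$$s_m=-\vartheta_mq_m,\qquad\vartheta_m=\beta(m,0)/\beta(0,m)>0\qquad(e\le m<2e).$$

Assume first that $q_{2e}=0$. Let $M\ge j$ be the largest index with $q_M\ne0$. Then $(E_{2e})$ and $(E_{2M})$ give $\beta(e,e)=\beta(M,M)=0$. But $\beta(i,i)/i$ is an affine function of $i$, and its value at $i=-1$ is $-2n(n-1)\neq0$. It cannot have two roots.

So $q_{2e}\ne0$. Then $n=2e+1$ and $k=j$. The nonzero $s_l$ have $l\in\{0,e,j\}$, and the nonzero $q_i$ have $i\in\{0,e,j,2e\}$.

If $2j\ne3e$, then $(E_{3e})$ gives $j=e+1$ and $(E_{2j})$ gives $j=2e-1$. These force $(e,j)=(2,3)$, contradicting $2j\neq3e$. Hence $(e,j)=(2v,3v)$ for some integer $v\geq1$.

Now $(E_{e+j})$ reads $\beta(e,j)\vartheta_j+\beta(j,e)\vartheta_e=0$. With $n=4v+1$ and $k=3v$, this becomes
$$6(3v+1)(2v-1)(8v^2-8v+1)+(2v+1)(4v-1)(v^2-16v-1)=0 .$$
The constant term is $-5$, and neither $v=1$ nor $v=5$ is a root. This contradiction proves that $k+a\ge e+j$.

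*The strict inequality.* Let $(e,j)=(2,3)$ and suppose that $k+a=5$. Then $(n,k)$ is $(6,3)$ or $(8,2)$. Neither satisfies $rn/2=5$ for an integer $r$. So we are in Case 2, where $k\geq3$, and hence $(n,k)=(6,3)$.

The equations $(E_2)$, $(E_3)$ and $(E_5)$ give
$$s_2=-\tfrac95q_2,\qquad s_3=-\tfrac35q_3,\qquad q_5=-\tfrac4{25}q_2q_3 .$$
This contradicts Lemma 5.1(ii). Since $k+a\in\frac12\mathbb Z$, we conclude that $k+a\ge\frac{11}2$. ∎

## 6. Construction of the reflections

### 6.1. Proof of Theorem 4.1

In each case we exhibit a positive combination of the functions $\omega$ that is nonnegative at every $X\subset H$. This contradicts Lemma 4.3. Points that are not poles of any field involved always contribute nonnegatively.

**Case $e\ge3$.** Use $\omega_{e,j}$.

- At a common pole it is nonnegative by Proposition 5.3.
- At a pole of $\Omega_e$ only, (4.2) gives $a\ge1$, so $ja-e>0$.
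- At a pole of $\Omega_j$ only, $a\ge(j-1)/2$, so $ea-j>0$.

**Case $e=2$, $j\ge5$.** Use $4\omega_{2,j}+\omega_2$.

- At a common pole, $a\ge2$ and both terms are nonnegative.
- At a pole of $\Omega_2$ only, $a\geq\frac12$ and the value is $(4j+1)a-10>0$.
- At a pole of $\Omega_j$ only, the value is $10a-4j\ge j-5\ge0$.

**Case $(e,j)=(2,3)$.** Here we also need $\Omega_5$. For $m=5$, the recursion (4.6) gives
$$\eta_2=\tfrac43W_2,\quad\eta_3=2W_3,\quad f_2=2F_2-\tfrac83\Gamma(W_2),\quad f_3=\tfrac43F_3-\tfrac83\Gamma(W_3),$$
and
$$\Omega_5=W_5+f_2W_3+f_3W_2+\tfrac23\partial_{W_2}W_3+2\partial_{W_3}W_2 .$$
The coefficient of $y^{-4}\partial_y$ at $X$ is
$$d_5+2c_2d_3+\tfrac43c_3d_2-\tfrac{16a+10}3d_2d_3 .$$
By (4.1),
$$d_2=\frac{3p_2}{2(n-1)},\qquad d_3=\frac{2p_3}{n-1},\qquad d_5=\frac{3p_5-p_2p_3}{n-1}.$$
So this coefficient equals
$$-\frac3{(n-1)^2}\big(5(n-1)q_5+(n+23)q_2q_3\big). \tag{6.1}$$

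*Suppose $\Omega_5=0$.* At a common pole of $\Omega_2$ and $\Omega_3$, (6.1) gives
$$\frac{q_5}{q_2q_3}=-\frac{n+23}{5(n-1)}.$$
Thus $q_5\ne0$, so $n\geq 6$. By Lemma 5.1(ii), $n\ge7$. Now use $\omega_2+\omega_3$.

- At a common pole it equals $2a-5\ge0$.
- At a pole of $\Omega_2$ only, it equals $4a-2\ge0$.
- At a pole of $\Omega_3$ only, it equals $3a-3\ge0$.

*Suppose $\Omega_5\ne0$.* Use $8\omega_{2,3}+\omega_{2,5}+\omega_{3,5}$. By (6.1), a pole of $\Omega_5$ with $q_2=0$ has $q_5\neq0$, and so $a\ge2$. The table covers every point that is a pole of at least one of the three fields. Its last row uses Proposition 5.3.

| Type of $X$ | $\omega_{2,3}$ | $\omega_{2,5}$ | $\omega_{3,5}$ |
|---|---|---|---|
| $n=3$ | $-\frac12$ | $\frac12$ | $\frac72$ |
| $n\ge4$, $q_2\ne0$, $q_3=0$ | $\ge1$ | $\ge-4$ | $\ge-2$ |
| $q_2=0$, $q_3\neq0$, not a pole of $\Omega_5$ (so $a\ge1$) | $2a-3$ | $6a$ | $5a-3$ |
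| $q_2=0$, a pole of $\Omega_5$ | $\ge1$ | $\ge-1$ | $\ge-4$ |
| $q_2q_3\ne0$ | $\ge\frac12$ | $\ge-\frac32$ | $\ge-\frac52$ |

The combination is nonnegative in every row. This proves Theorem 4.1. ∎

### 6.2. Proof that (d)⇒(a)

Let $\ell\ge3$ be arbitrary. Localizations inherit the Dunkl metric. The normals of two distinct hyperplanes are orthogonal unless their intersection has $n_X\ge3$.

Fix $H$. For $X\subset H$ with $n_X\ge3$, let $g_X$ be the order of the group of unitary maps that fix $H$ pointwise and permute the hyperplanes through $X$.

By irreducibility, such an $X$ exists. For each of them, some hyperplane $K\not\supset X$ is not orthogonal to all hyperplanes through $X$. The localization at $X\cap K$ is then irreducible of rank three. So $g_X\ge2$ by Theorem 4.1.

Choose $X$ with $g_X$ minimal, and let $X'\subset H$ be another flat with $n_{X'}\geq3$. The localization at $X\cap X'$ is irreducible of rank three. Its integer $e$ from Theorem 4.1 divides both $g_X$ and $g_{X'}$. Also $e=g_{X''}$ at any of its points $X''\subset H$ with $p_e\ne0$.

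By minimality, $e=g_X$, so $g_X\mid g_{X'}$. Hence the unitary reflection $r_H$ of order $g_X$ in $H$ preserves $\mathcal A$.

The group $G$ generated by the $r_H$ permutes $\mathcal A$. By irreducibility, the kernel of this action consists of scalars. The determinants of elements of $G$ lie in a finite group. Hence $G$ is a finite reflection group.

It remains to show that $G$ has no other mirrors. Suppose $\mathcal B$ is an orbit of mirrors disjoint from $\mathcal A$. The polynomial $\prod_{K\in\mathcal B}\alpha_K$ is semi-invariant. It does not vanish identically on any $H\in\mathcal A$, so every $r_H$ fixes it. It is therefore $G$-invariant. But an invariant cannot vanish to order exactly one along a mirror. ∎

## 7. Freeness and the corollaries

**Proof that (a)⇒(b).** We follow the approach to vector-valued quasi-invariants in [BC].

Let $\mathcal A$ be the reflection arrangement of $G$, and let $G_H$ be the pointwise stabilizer of $H$, of order $e_H$. For $i\in\mathbb Z/e_H$, let $\epsilon_{H,i}\in\mathbb CG_H$ be the primitive idempotent fixing $\alpha_H^i$.

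Take $G$-invariant parameters $b_{H,i}$ with $b_{H,0}=0$. The rational Cherednik algebra is generated by $\mathbb C[V]$, $G$, and the Dunkl operators
$$\nabla_\xi=\partial_\xi-\sum_H\frac{\alpha_H(\xi)}{\alpha_H}\sum_ib_{H,i}\,\epsilon_{H,i}.$$
Its category $\mathcal O$ consists of the finitely generated modules on which the $\nabla_\xi$ act locally nilpotently. Its Hecke algebra has parameters $\exp\big(2\pi\sqrt{-1}\,(i-b_{H,i})/e_H\big)$, up to simultaneous inversion.

We use the following result [GGOR; BC, §6]. If the Hecke algebra is the group algebra $\mathbb CG$, then $\mathcal O$ is semisimple and its objects are direct sums of standard modules. In particular, they are free over $\mathbb C[V]$.

Set $b_{H,1}=2$. If $e_H\ge3$, set $b_{H,-1}=-2$. Set all other parameters to zero. The map $i\mapsto i-b_{H,i}$ permutes $\mathbb Z/e_H$. So the Hecke relations say that the braid reflection around $H$ has $e_H$th power $1$. By [BMR], the Hecke algebra is then $\mathbb CG$.

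Let the Cherednik algebra act on rational vector fields, with $\partial_\xi$ acting on coefficients and $G$ acting naturally. We claim that it preserves $D(\mathcal A,2)$.

It suffices to check this at the generic point of each $H=\{x=0\}$. The terms with $K\ne H$ cause no difficulty, because $D(\mathcal A,2)$ is $G$-stable. Neither do derivatives tangent to $H$. For $\eta$ tangent to $H$ and independent of $x$, the remaining part of $\nabla_{\partial_x}$ acts by
$$x^m\eta\mapsto(m-b_{H,m})x^{m-1}\eta,\qquad x^m\partial_x\mapsto(m-b_{H,m-1})x^{m-1}\partial_x .$$
The first expression vanishes for $m=0$, and the second for $m=2$. This proves the claim.

The $\nabla_\xi$ lower degrees, so $D(\mathcal A,2)$ lies in $\mathcal O$ and is free. This completes the proof of Theorem A. ∎

**Proof of Corollary B.** For $m=1$ we have a triangle. Let $m\ge2$. Every point is missed by some line of the arrangement, so it lies on at most $m+1<2m$ lines. Hence the arrangement is irreducible and satisfies (c). Apply Theorem A and the Shephard–Todd classification. ∎

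**Proof of Corollary C.** Abe [A] proved that the two exponents of a rank two multiarrangement of $n\geq3$ lines differ by at most $n-2$, provided each multiplicity is less than half the total. So $\Delta_X\le n_X-2$ for every $c$. If (2.1) holds for infinitely many $c$, then $\sum r_i\mu_i^2\le\Lambda$. Lemma 2.1 gives (d), and hence (a).

Now let $\mathcal A$ be real and satisfy (d). By uniqueness, its Dunkl metric is invariant under complex conjugation. The $t_i$ may then be taken real, so $p_2>0$ whenever $n_X\ge3$. Thus every $r_H$ has order two and is real, and $\mathcal A$ is a Coxeter arrangement. The remaining implication is Terao's theorem [T]. ∎
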